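# Two problems of Erdős and Hajnal on subgraphs of uncountably chromatic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in ZFC, a graph of chromatic number $\aleph_1$ with no infinitely connected subgraph, countable or uncountable. This settles the remaining version of a problem of Erdős and Hajnal. More generally, for every infinite cardinal $\kappa$, we show that $\kappa^{++}$ is the least chromatic number that forces a $\kappa$-connected subgraph. We also give a ZFC counterexample, at every infinite successor cardinal $\lambda$, to the Erdős–Hajnal conjecture that every $\lambda$-chromatic graph has a triangle-free $\lambda$-chromatic subgraph.

## 1. Introduction

We work in ZFC. Subgraphs need not be induced, and $\kappa$ always denotes an infinite cardinal. A graph is *$\kappa$-connected* if it has at least $\kappa$ vertices and remains connected whenever fewer than $\kappa$ vertices are deleted. *Infinitely connected* means $\aleph_0$-connected.

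### Connectivity

Finite graphs of large chromatic number contain highly connected subgraphs of large chromatic number [2]. Erdős and Hajnal asked whether every graph of chromatic number $\aleph_1$ has an infinitely connected, uncountably chromatic subgraph. They asked this in 1966 for graphs of size $\aleph_1$ [5], and in 1985 in general [6]. The best previous results are as follows.

* Komjáth [9] proved that every uncountably chromatic graph has an uncountably chromatic $n$-connected subgraph for each finite $n$. Thomassen [16] proved that it has an uncountably chromatic, infinitely *edge*-connected subgraph.
* Komjáth [10, 11] showed that for graphs of size $\aleph_1$ the answer is positive under the Proper Forcing Axiom (PFA), and consistently negative.
* D. Soukup [14] constructed in ZFC an $\aleph_1$-chromatic graph with no *uncountable* infinitely connected subgraph. Bowler and Pitz [4] gave an elementary example.

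These two ZFC examples contain infinite cliques. They leave open the following question, stated in [4, Remark (3)] and listed as Problem 1068 in [3].

> Does every uncountably chromatic graph have a countably infinite, infinitely connected subgraph?

The case $\kappa=\aleph_0$ of our main theorem shows that the answer is no.

**Theorem A.** *For every infinite cardinal $\kappa$ and every positive integer $r$, there is a graph with $2^\kappa$ vertices and chromatic number $\kappa^+$ that has no $\kappa$-connected subgraph and no odd cycle of length at most $r$.*

For $\kappa=\aleph_0$, Komjáth's theorem shows that ZFC cannot provide an example of size $\aleph_1$, provided PFA is consistent. The chromatic number is also best possible, because the Erdős–Hajnal question has a positive answer one cardinal higher.

**Theorem B.** *Let $\kappa<\mu$ be infinite cardinals. Every graph of chromatic number greater than $\mu$ has a $\kappa$-connected subgraph of chromatic number greater than $\mu$.*

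Together, these theorems decide the problem for all pairs of infinite cardinals, with no assumption on cardinal arithmetic.

**Corollary C.** *Let $\kappa$ and $\lambda$ be infinite cardinals.*

1. *Every $\lambda$-chromatic graph has a $\kappa$-connected subgraph if and only if $\lambda>\kappa^+$.*
2. *Every $\lambda$-chromatic graph has a $\kappa$-connected $\lambda$-chromatic subgraph if and only if $\lambda>\kappa^+$ and $\lambda$ is a successor cardinal.*

### Triangle-free subgraphs

Erdős and Hajnal also conjectured that, for infinite $\lambda$, every $\lambda$-chromatic graph has a triangle-free $\lambda$-chromatic subgraph (see [12] and Problem 740 in [3]). Rödl [13] proved this for $\lambda=\aleph_0$, and Steiner [15] recently extended that case to all short odd cycles.

Komjáth and Shelah [12] used forcing to obtain a counterexample for $\lambda=\aleph_1$. They wrote that the conjecture "is probably false already in ZFC, but we have been unable to show this". We confirm their prediction.

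**Theorem D.** *For every infinite cardinal $\kappa$ there is a graph with $2^\kappa$ vertices and chromatic number $\kappa^+$ in which every subgraph without an infinite clique has chromatic number at most $\kappa$.*

We do not address this second conjecture at uncountable limit cardinals.

### The method

An *$\mathbb R$-grading* of a partial order is a strictly increasing map into $\mathbb R$. Our main construction resembles Adam-Day's solution [1] of a problem of Favre and Jonsson on $\mathbb R$-trees. He takes a well-founded tree with no $\mathbb R$-grading and inserts a real interval at each successor step. The result is locally well behaved, but a global parametrisation of it would grade the original tree.

For Theorem A, we insert at successor steps a step of Zykov's construction [17], in which a new vertex is joined to one vertex from each of several disjoint graphs. Here those disjoint graphs are cones of the very tree on which the graph is being defined. A proper colouring with countably many colours would then give an $\mathbb R$-grading of a chain of type $\omega_1$. Passing to a cone on which the set of colours is stable is related to the "small and large colours" argument of Hajnal and Komjáth [8].

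For Theorem D we use the tree of injective sequences on which the counterexample in [1] is built. That tree goes back to Laver and Baumgartner, and a subtree of it is used in [4].

The only external result we need is the classical existence of graphs of large chromatic number without short odd cycles. It is used only in §2.4, and is not needed for the triangle-free case of Theorem A.

## 2. Proof of Theorem A

### 2.1. The graph

Write $\operatorname{lh}(p)$ for the length of a transfinite sequence $p$, and $pa$ for $p$ followed by the letter $a$.

Fix an alphabet $\Lambda$ of size $2^\kappa$ with a distinguished letter $0$. Let $T$ be the set of sequences $t$ over $\Lambda$, of length less than $\kappa^+$, such that **every interval of positions of order type $\kappa+1$ contains a position at which $t$ is $0$**. Order $T$ by extension, and put
$$T_p=\{t\in T:t\supseteq p\}.$$

The set $T$ has size $2^\kappa$ and is closed under taking initial segments and under appending $0$. It is also closed under unions of increasing sequences of length less than $\kappa^+$. Indeed, such a union has length less than $\kappa^+$. Any interval of its positions of type $\kappa+1$ has a largest element, so it lies in the domain of one term of the sequence.

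For $t\in T$, put
$$\rho(t)=\sup\{\alpha+1:t(\alpha)=0\},\qquad R(t)=[\rho(t),\operatorname{lh}(t)),$$
where $\sup\varnothing=0$. Thus $R(t)$ is the final run of nonzero letters: a position $\alpha$ of $t$ belongs to $R(t)$ exactly when $t$ has no zero at or after $\alpha$. The order type of $R(t)$ is at most $\kappa$. If it is less than $\kappa$, then $ta\in T$ for every $a\in\Lambda$.

For each $p\in T$, fix a surjection
$$\varphi_p:\Lambda\setminus\{0\}\longrightarrow T_{p0}.$$
For $t\in T$ and $\alpha\in R(t)$, put $u_\alpha(t)=\varphi_{t\restriction\alpha}(t(\alpha))$. Define
$$A(t)=\{u_\alpha(t):\alpha\in R(t)\},\qquad B(t)=T_t\cup A(t).$$
Since $u_\alpha(t)$ extends $(t\restriction\alpha)0$ and $t(\alpha)\ne0$,
$$u_\alpha(t)\text{ and }t\text{ are incomparable and first differ at position }\alpha. \tag{1}$$
In particular, $A(t)\cap T_t=\varnothing$.

**Definition.** The graph $G_\kappa$ has vertex set $T$, and its edges are the pairs $\{t,u\}$ with $u\in A(t)$.

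**Lemma 1.** *Let $p\in T$.*

(a) *$A(p0)=\varnothing$. If $a\neq0$ and $pa\in T$, then $A(pa)=A(p)\cup\{\varphi_p(a)\}$ and $|A(pa)|<\kappa$.*

(b) *If $t\in T_p$, then $A(t)\subseteq B(p)$.*

(c) *If $u\in A(p)$, then $A(u)\cap B(p)=\varnothing$. In particular, $A(p)$ is independent.*

(d) *If $u\in A(p)$, then $\rho(u)>\rho(p)$.*

*Proof.* (a) The identities follow from the definition. The order type of $R(pa)$ is a successor ordinal that is at most $\kappa$, so it is less than $\kappa$.

(b) Let $\alpha\in R(t)$. If $\alpha\ge\operatorname{lh}(p)$, then $u_\alpha(t)\in T_p$. Otherwise $\alpha\in R(p)$ and $u_\alpha(t)=u_\alpha(p)$.

(c) Write $u=u_\alpha(p)$ and $q=(p\restriction\alpha)0$. By (a) and (b), $A(u)\subseteq B(q)=T_q$. Every member of $T_q$ first differs from $p$ at position $\alpha$. By (1), the only such member of $B(p)$ is $u$, and $u\notin A(u)$.

(d) If $u=u_\alpha(p)$, then $u(\alpha)=0$, so $\rho(u)>\alpha\ge\rho(p)$. ∎

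By (d), $\rho$ is a proper colouring, so $\chi(G_\kappa)\le\kappa^+$. Also, $G_\kappa$ is triangle-free. In a triangle, the vertex $p$ with least $\rho$ would have both other vertices in $A(p)$, contrary to (c).

### 2.2. There is no $\kappa$-connected subgraph

Suppose that $G_\kappa$ has a $\kappa$-connected subgraph, with vertex set $W$. Then the induced subgraph $G_\kappa[W]$ is also $\kappa$-connected. We follow $W$ along a branch of $T$.

**Lemma 2.** *If $W\subseteq B(p)$, then $W\subseteq B(pa)$ for some $a\in\Lambda$ with $pa\in T$.*

*Proof.* The set $B(p)$ is the disjoint union of $A(p)\cup\{p\}$, the cone $T_{p0}$, and the cones $T_{pa}$ with $a\ne0$ and $pa\in T$. By (1) and Lemma 1:

* if $v\in A(p)\cup\{p\}$, then $A(v)\cap T_p=\varnothing$;
* if $v\in T_{p0}$, then $A(v)\subseteq T_{p0}$;
* if $v\in T_{pa}$ with $a\neq0$, then $A(v)\subseteq T_{pa}\cup A(pa)$, where $A(pa)\subseteq A(p)\cup T_{p0}$.

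Suppose first that $W$ meets $T_{pa}$ for some $a\ne0$. By the three statements above, every edge of $G_\kappa[B(p)]$ with exactly one end in $T_{pa}$ has its other end in $A(pa)$. Since $|A(pa)|<\kappa$, the graph $G_\kappa[W\setminus A(pa)]$ is connected. It meets $T_{pa}$, and none of its edges leaves $T_{pa}$. Hence $W\subseteq T_{pa}\cup A(pa)=B(pa)$.

Otherwise $W\subseteq (A(p)\cup\{p\})\cup T_{p0}$. There are no edges between these two sets, so $W$ lies in one of them. The first induces a star with centre $p$, by Lemma 1(c), and a star has no $\kappa$-connected subgraph. Hence $W\subseteq T_{p0}=B(p0)$. ∎

**Lemma 3.** *If $p\in T$ has limit length $\delta$, then $\bigcap_{\gamma<\delta}B(p\restriction\gamma)\subseteq B(p)$.*

*Proof.* Let $v$ lie in the intersection, and suppose that $v\notin T_p$. There is $\beta<\delta$ such that $v$ does not extend $p\restriction\beta$. Hence $v\in A(p\restriction\gamma)$ whenever $\beta\le\gamma<\delta$.

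By (1), $v$ and $p$ first differ at some position $\alpha<\beta$, and for each such $\gamma$ we have $\alpha\in R(p\restriction\gamma)$ and $v=u_\alpha(p\restriction\gamma)$. Thus $p$ has no zero at or after $\alpha$. Therefore $\alpha\in R(p)$ and $v=u_\alpha(p)\in A(p)$. ∎

We have $W\subseteq T=B(\varnothing)$. Using Lemma 2 at successor steps and Lemma 3 at limits, we obtain an increasing sequence $(p_\alpha)_{\alpha<\kappa^+}$ in $T$ with
$$\operatorname{lh}(p_\alpha)=\alpha\quad\text{and}\quad W\subseteq B(p_\alpha).$$

Take $w\in W$ and let $\gamma=\operatorname{lh}(w)$. By the definition of $T$, the sequence $p_{\gamma+\kappa+1}$ has a zero at some position $\alpha\ge\gamma$. By Lemma 1(a), $B(p_{\alpha+1})=T_{p_{\alpha+1}}$. Every member of this set has length greater than $\gamma$, so it does not contain $w$. This contradiction proves that **$G_\kappa$ has no $\kappa$-connected subgraph**.

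### 2.3. The chromatic number

Call a map $K:T\to\mathcal P(\kappa)$ *decreasing* if $K(q)\subseteq K(p)$ whenever $q\in T_p$. Call $p$ *$K$-stable* if $K$ is constant on $T_p$.

**Lemma 4.** *If $K$ is decreasing, then every $p\in T$ has a $K$-stable extension.*

*Proof.* Otherwise, taking unions at limits, we can build an increasing sequence $(p_\alpha)_{\alpha<\kappa^+}$ in $T_p$ with $K(p_{\alpha+1})\subsetneq K(p_\alpha)$ for all $\alpha$. The differences $K(p_\alpha)\setminus K(p_{\alpha+1})$ are $\kappa^+$ pairwise disjoint nonempty subsets of $\kappa$, which is impossible. ∎

For $\kappa=\aleph_0$, this is the grading obstruction mentioned in the introduction: the map $\alpha\mapsto\sum_{n\notin K(p_\alpha)}2^{-n}$ would be an $\mathbb R$-grading of $\omega_1$.

Call $D\subseteq T$ *dense above $q$* if $D$ meets $T_s$ for every $s\in T_q$.

**Lemma 5.** *Let $q\in T$ with $R(q)=\varnothing$, and let $D_i$ be dense above $q$ for each $i<\kappa$. Then some $t\in T_q$ with $\rho(t)=\operatorname{lh}(q)$ has a neighbour in every $D_i$.*

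*Proof.* We build an increasing sequence $(q_i)_{i\le\kappa}$ in $T$, where $q_i$ is $q$ followed by a sequence of nonzero letters of length $i$. Put $q_0=q$ and take unions at limits.

Given $q_i$ with $i<\kappa$, choose $v_i\in D_i\cap T_{q_i0}$, and choose $a_i\ne0$ with $\varphi_{q_i}(a_i)=v_i$. Put $q_{i+1}=q_ia_i$. This lies in $T$ because $R(q_i)$ has order type $i<\kappa$.

Then $t=q_\kappa$ satisfies $\rho(t)=\operatorname{lh}(q)$ and $A(t)=\{v_i:i<\kappa\}$. ∎

Suppose that $c:T\to\kappa$ is a proper colouring of $G_\kappa$. The map $K(p)=c[T_p]$ is decreasing, so there is a $K$-stable node $p$. List $K(p)$ as $\{k_i:i<\kappa\}$, with repetitions if necessary. By stability, each colour class $c^{-1}(k_i)$ is dense above $p0$.

Lemma 5 gives $t\in T_{p0}$ with a neighbour of every colour in $K(p)$. But $c(t)\in K(p)$, a contradiction. Hence **$\chi(G_\kappa)=\kappa^+$**.

This proves Theorem A for $r\le4$, and already answers the question in the introduction.

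### 2.4. Excluding short odd cycles

Erdős and Hajnal [5] proved that for every infinite cardinal $\lambda$ and every positive integer $r$, there is a graph of size and chromatic number $\lambda$ with no odd cycle of length at most $r$. Any graph with a homomorphism to it also has no such cycle. The following proposition therefore completes the proof of Theorem A.

**Proposition 6.** *Let $X$ be a graph on the vertex set $\kappa^+$ with $\chi(X)=\kappa^+$. Then $G_\kappa$ has a spanning subgraph of chromatic number $\kappa^+$ that has a homomorphism to $X$.*

*Proof.* Fix $h:\kappa^+\to\kappa^+$ taking every value unboundedly often, and put $\ell(t)=h(\rho(t))$. Let $H$ be the spanning subgraph of $G_\kappa$ consisting of the edges $st$ for which $\ell(s)\ell(t)\in E(X)$. Then $\ell$ is a homomorphism from $H$ to $X$. By appending zeros we see that
$$\text{for all }p\in T\text{ and }x<\kappa^+\text{, some }q\in T_p\text{ has }R(q)=\varnothing\text{ and }\ell(q)=x. \tag{2}$$

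Suppose that $c:T\to\kappa$ properly colours $H$. For $x<\kappa^+$, define the decreasing map
$$K_x(p)=\{c(t):t\in T_p,\ \ell(t)=x\}.$$
By Lemma 4 and closure under unions, there is an increasing sequence $(p_x)_{x<\kappa^+}$ in $T$ such that $p_x$ is $K_x$-stable. Put
$$C_x=K_x(p_x),\qquad L_x=\bigcup\{C_y:xy\in E(X)\}.$$

We claim that $C_x\setminus L_x\ne\varnothing$ for every $x$. By (2), $C_x$ is nonempty, so we may assume that $L_x\neq\varnothing$. List $L_x$ as $\{k_i:i<\kappa\}$, and choose neighbours $y_i$ of $x$ in $X$ with $k_i\in C_{y_i}$. Choose $z<\kappa^+$ above $x$ and all the $y_i$. By (2), there is $q\in T_{p_z}$ with $R(q)=\varnothing$ and $\ell(q)=x$.

By stability, each set
$$D_i=\{s\in T:\ell(s)=y_i,\ c(s)=k_i\}$$
is dense above $q$. Lemma 5 gives $t\in T_q$ with $\ell(t)=x$ and with a neighbour in every $D_i$. The edges to these neighbours belong to $H$. Hence $c(t)\in C_x\setminus L_x$, proving the claim.

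Put $d(x)=\min(C_x\setminus L_x)$. If $xy\in E(X)$, then $d(y)\in L_x$ and $d(x)\notin L_x$. Thus $d$ properly colours $X$ with $\kappa$ colours, a contradiction. ∎

## 3. Proofs of Theorem B and Corollary C

In this section $G=(V,E)$ is an arbitrary graph. We prove the following structure theorem.

**Theorem 7.** *There is a family of pairwise disjoint subsets of $V$, each contained in a $\kappa$-connected subgraph of $G$, such that the edges lying inside no member of the family can be oriented with all out-degrees at most $\kappa$.*

For $C\subseteq V$, let $N(C)$ be the set of vertices outside $C$ that have a neighbour in $C$. Call $C$ *terminal* if $|C|\le\kappa$ or $C$ is contained in a $\kappa$-connected subgraph of $G$.

A *splitting* of $C$ is a partition of $C$ into nonempty pieces $D$, together with sets $S(D)\subseteq C\setminus D$ of size less than $\kappa$, such that
$$\text{if }u\in D\text{ and }v\in D'\text{ are adjacent and }D\neq D',\text{ then }v\in S(D)\text{ or }u\in S(D'). \tag{3}$$

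**Lemma 8.** *Let $C$ and $Z$ be disjoint subsets of $V$ with $|Z|=\kappa$. Then $C$ has a splitting in which every piece $D$ is terminal or satisfies $Z\not\subseteq N(D)$.*

*Proof.* We remove pieces from $C$ by transfinite recursion. If $C'$ is the set that remains, choose, if possible, a nonempty $D\subseteq C'$ such that
$$Z\not\subseteq N(D)\quad\text{and}\quad |N(D)\cap C'|<\kappa.$$
Remove $D$ and put $S(D)=N(D)\cap C'$.

Let $C^*$ be the set that remains when no further choice is possible. If it is nonempty, make it a last piece, with $S(C^*)=\varnothing$. For an edge between two pieces, the end in the later piece lies in the set $S$ of the earlier piece, so (3) holds. It remains to show that $C^*$ is terminal.

This is clear if $G[C^*\cup Z]$ is $\kappa$-connected. Otherwise, since this graph has at least $\kappa$ vertices, there is a partition
$$C^*\cup Z=L_0\cup S\cup L_1$$
with $|S|<\kappa$, with $L_0$ and $L_1$ nonempty, and with no edge between $L_0$ and $L_1$.

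If $Z$ meets $L_i$, then $L_{1-i}\subseteq Z$. For otherwise we could remove $D=L_{1-i}\setminus Z$: it satisfies $N(D)\cap C^*\subseteq S$, and no vertex of $Z\cap L_i$ lies in $N(D)$.

Since $|Z|>|S|$, the set $Z$ meets one of the two sides, say $L_0$. Then $L_1\subseteq Z$. In particular $Z$ meets $L_1$, so $L_0\subseteq Z$ as well. Hence $C^*\subseteq S$, and $C^*$ is terminal. ∎

*Proof of Theorem 7.* We may assume that $V$ is infinite. Fix a well-ordering of $V$.

**The recursion.** We define successively finer partitions $\mathcal Q_\alpha$ of $V$, and write $C_\alpha(v)$ for the class of $v$ in $\mathcal Q_\alpha$. Start with $\mathcal Q_0=\{V\}$. At a limit $\delta$, put $C_\delta(v)=\bigcap_{\alpha<\delta}C_\alpha(v)$.

The partition $\mathcal Q_{\alpha+1}$ is obtained by choosing a splitting of every class of $\mathcal Q_\alpha$. Write $S_\alpha(v)$ for the set that this splitting assigns to the piece $C_{\alpha+1}(v)$. Then $S_\alpha(v)\subseteq C_\alpha(v)\setminus C_{\alpha+1}(v)$, so for fixed $v$ these sets are pairwise disjoint. We say that the members of $S_\alpha(v)$ are *born at $\alpha$* (with respect to $v$).

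To specify the splittings, put
$$M_\alpha(v)=N(C_\alpha(v))\cap\bigcup_{\beta<\alpha}S_\beta(v).$$
Well-order this set by time of birth, breaking ties by the fixed well-ordering of $V$. The resulting ordered set is the same for all $v$ in one class of $\mathcal Q_\alpha$. Split a class $C=C_\alpha(v)$ as follows.

1. If $C$ is terminal, use the single piece $C$, with $S(C)=\varnothing$.
2. If $C$ is not terminal and $|M_\alpha(v)|<\kappa$, choose $w\in C$. Use the pieces $\{w\}$ and $C\setminus\{w\}$, with $S(\{w\})=\varnothing$ and $S(C\setminus\{w\})=\{w\}$.
3. If $C$ is not terminal and $|M_\alpha(v)|\ge\kappa$, apply Lemma 8, taking $Z$ to be the initial segment of $M_\alpha(v)$ of order type $\kappa$.

Under rules 2 and 3, every piece is a proper subset of $C$. For rule 3, this is because $C$ is not terminal and $Z\subseteq N(C)$. Consequently, all classes are terminal at stage $\theta=|V|^+$.

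**Claim.** *$|M_\alpha(v)|\le\kappa$ for all $\alpha$ and $v$.*

Fix $v$ and omit it from the notation. Since the sets $C_\alpha$ decrease,
$$\text{if }\alpha\le\beta\text{ and }w\in M_\beta\text{ is born before }\alpha,\text{ then }w\in M_\alpha. \tag{4}$$

Suppose that $\delta$ is least with $|M_\delta|>\kappa$. As $M_0=\varnothing$ and $M_{\alpha+1}\subseteq M_\alpha\cup S_\alpha$, the ordinal $\delta$ is a limit. By (4), $M_\delta\subseteq\bigcup_{\alpha\in I}M_\alpha$ for every cofinal $I\subseteq\delta$. Hence $\operatorname{cf}(\delta)>\kappa$.

We can therefore choose $\alpha<\delta$ such that at least $\kappa$ members of $M_\delta$ are born before $\alpha$. By (4), the set
$$Y=\bigcap_{\alpha\le\beta<\delta}M_\beta$$
has at least $\kappa$ elements. Also by (4), the sets $M_\beta\cap M_\alpha$ decrease as $\beta\ge\alpha$ increases. Since $|M_\alpha|\le\kappa<\operatorname{cf}(\delta)$, there is $\beta\in[\alpha,\delta)$ with $M_\beta\cap M_\alpha=Y$.

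Thus $Y$ consists precisely of the members of $M_\beta$ born before $\alpha$. It is an initial segment of $M_\beta$ of order type at least $\kappa$. If $C_\beta$ is not terminal, then rule 3 applies to it, with
$$Z\subseteq Y\subseteq M_{\beta+1}\subseteq N(C_{\beta+1}).$$
By Lemma 8, $C_{\beta+1}$ is then terminal. If $C_\beta$ is terminal, then so is $C_{\beta+1}=C_\beta$.

In either case, $C_\gamma=C_{\beta+1}$ and $S_\gamma=\varnothing$ for all $\gamma\ge\beta+1$. Hence $M_\delta=M_{\beta+1}$, contrary to the choice of $\delta$. This proves the claim.

**The orientation.** Let $uv$ be an edge between different classes of $\mathcal Q_\theta$. The first stage at which $u$ and $v$ lie in different classes is a successor $\alpha+1$. By (3), we may name the ends so that $v\in S_\alpha(u)$. Since $v$ is adjacent to $u\in C_\theta(u)$, we have $v\in M_\theta(u)$. Orient the edge from $u$ to $v$.

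Orient the edges inside classes of size at most $\kappa$ arbitrarily. By the claim, all out-degrees are at most $\kappa$. The classes of size greater than $\kappa$ are terminal, so they form the required family. ∎

The next lemma is classical and goes back to Fodor [7]. We include its short proof.

**Lemma 9.** *If a graph has an orientation with all out-degrees at most $\kappa$, then its vertices can be well-ordered so that each has at most $\kappa$ earlier neighbours. In particular, its chromatic number is at most $\kappa^+$.*

*Proof.* We use induction on the number $\nu$ of vertices. If $\nu\le\kappa^+$, any well-ordering of type $\nu$ works.

Otherwise, list the vertices as $(v_\xi)_{\xi<\nu}$, and let $V_\xi$ be the closure of $\{v_\eta:\eta<\xi\}$ under taking out-neighbours. These sets form a continuous increasing chain, and $|V_\xi|\le|\xi|+\kappa<\nu$. Well-order each layer $V_{\xi+1}\setminus V_\xi$ by induction, and concatenate the layers. If $v\notin V_\xi$, then every neighbour of $v$ in $V_\xi$ is an out-neighbour of $v$. So each vertex has at most $\kappa$ earlier neighbours.

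Greedy colouring along this order uses at most $\kappa^+$ colours. ∎

*Proof of Theorem B.* Suppose that every $\kappa$-connected subgraph of $G$ has chromatic number at most $\mu$. Take the family from Theorem 7. Its members are disjoint, so some colouring $V\to\mu$ is proper on all edges inside them. By Lemma 9, some colouring $V\to\kappa^+$ is proper on all remaining edges. The product colouring gives $\chi(G)\le\mu\cdot\kappa^+=\mu$. ∎

*Proof of Corollary C.* The positive assertions follow from Theorem B, taking $\mu=\kappa^+$ for part 1 and $\mu^+=\lambda$ for part 2.

If $\lambda=\nu^+\le\kappa^+$, then $G_\nu$ has chromatic number $\lambda$. It has no $\nu$-connected subgraph, and hence no $\kappa$-connected subgraph.

If $\lambda$ is a limit cardinal, including $\aleph_0$, take the disjoint union of complete graphs of all sizes less than $\lambda$. It has chromatic number $\lambda$, but no connected subgraph of chromatic number $\lambda$. If also $\lambda\le\kappa^+$, then $\lambda\le\kappa$. Every component then has fewer than $\kappa$ vertices, so there is no $\kappa$-connected subgraph. ∎

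## 4. Proof of Theorem D

Let $\mathrm{In}_\kappa$ be the tree of all injective maps from ordinals into $\kappa$, ordered by extension. Let $\Gamma$ be its comparability graph: two sequences are adjacent when one properly extends the other. All lengths are less than $\kappa^+$, and $\Gamma$ has $2^\kappa$ vertices.

**The chromatic number is $\kappa^+$.** This part is well known. Colouring by length gives $\chi(\Gamma)\le\kappa^+$.

Suppose that $c:\mathrm{In}_\kappa\to\kappa$ is a proper colouring. Define $b(\alpha)=c(b\restriction\alpha)$ by recursion on $\alpha<\kappa^+$. If $b\restriction\alpha$ is injective, then the sequences $b\restriction\beta$ with $\beta\le\alpha$ form a clique. Their colours are distinct, so $b\restriction(\alpha+1)$ is injective. Injectivity is also preserved at limits. The recursion therefore produces an injection $\kappa^+\to\kappa$, which is impossible.

**Subgraphs without infinite cliques are $\kappa$-colourable.** Let $H$ be such a subgraph. For $t\in V(H)$, put
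$$D_t=\{\alpha<\operatorname{lh}(t):t\restriction\alpha\text{ is adjacent to }t\text{ in }H\}.$$
Choose an inclusion-maximal $F_t\subseteq D_t$ such that $\{t\restriction\alpha:\alpha\in F_t\}$ is a clique of $H$. Then $F_t$ is finite. Colour $t$ by
$$c(t)=t[F_t]=\{t(\alpha):\alpha\in F_t\}.$$
Each colour is a finite subset of $\kappa$, so at most $\kappa$ colours are used.

Suppose that $s\subsetneq t$ are adjacent in $H$ and $c(s)=c(t)$. Then
$$t[F_s]=s[F_s]=t[F_t].$$
Since $t$ is injective, $F_s=F_t$. Hence $s$ is adjacent in $H$ to $s\restriction\alpha=t\restriction\alpha$ for every $\alpha\in F_t$. Moreover, $\operatorname{lh}(s)\in D_t\setminus F_t$. So the set $F_t\cup\{\operatorname{lh}(s)\}$ contradicts the maximality of $F_t$. Thus $c$ is proper. ∎

**Remark.** The second half of the proof uses only a labelling of the successor nodes by $\kappa$ labels that is injective on chains. Here the node $t\restriction(\alpha+1)$ has label $t(\alpha)$. For $\kappa=\aleph_0$, a well-founded tree has such a labelling exactly when it is $\mathbb R$-gradable, by a lemma of Galvin proved in [1, §3]. Its comparability graph is countably chromatic exactly when it is $\mathbb Q$-gradable. So every well-founded tree that is $\mathbb R$-gradable but not $\mathbb Q$-gradable gives a counterexample to the triangle-free conjecture.
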